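\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{defn}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newenvironment{pf}[1][Proof]{\par\noindent{\sc #1.}\ }{\hfill$\square$\par\medskip}
\newcommand{\K}{\mathbb K}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\coker}{\operatorname{coker}}

\title{\bf LIE ALGEBROIDS AND SINGULAR POINTS OF POISSON-NIJENHUIS STRUCTURES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Analytic germs of Nijenhuis tensors, at arbitrary singular points, are put in one-to-one correspondence with one-parameter families of Lie algebroids. Germs of nondegenerate Poisson pencils correspond in the same way to curves of Poisson tensors. This gives a necessary and sufficient condition for the stability of a large class of singular points, and solves the analytic linearization problem for every left-symmetric algebra with a unit.
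\end{abstract}

\section{INTRODUCTION}

A Nijenhuis tensor $N$ on a manifold $M$ turns $TM$ into a Lie algebroid $(TM)_N$ with anchor $N$ \cite{KSM}, and a Poisson-Nijenhuis structure makes this algebroid one half of a Lie bialgebroid \cite{KS}. Grabowski and Urba\'nski \cite{GU} carried these constructions over to arbitrary Lie algebroids and described the Poisson maps which connect the resulting structures. This paper goes in the opposite direction. We ask which Lie algebroids arise from Nijenhuis tensors on manifolds, and whether their isomorphism classes determine the tensors.

The question matters most at singular points, where the Jordan type of $N$ changes. The description, stability and linearization of such points are central problems in the programme of Bolsinov, Konyaev and Matveev \cite{BKM}. The closest results known to us are the following. A point is stable if the coefficients of the characteristic polynomial have independent differentials there \cite{BKM}. Analytic tensors with one Jordan block per eigenvalue admit companion forms, and they are classified in dimension two \cite{BKM3}. Linearization has been treated in dimension two \cite{Ko}, for a list of three-dimensional linear parts \cite{MS}, and, formally and analytically, for $\operatorname{diag}(x^1,\dots,x^n)$ \cite{BKM}. Nondegenerate Poisson pencils are classified at regular points \cite{Tu} and at singular points subject to genericity assumptions \cite{GZ,BKM}.

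Two matrices are similar exactly when their characteristic matrices $N-z$ are equivalent by transformations depending on $z$. Our main result, Theorem \ref{main}, is a nonlinear version of this fact, with no restriction on the dimension or on the singularity. The germ of $N$ is determined by the family of Lie algebroids $(TM)_{N-z}$, taken up to isomorphisms which depend on $z$ and fix the base point. Moreover, up to trivial factors, {\em every} family of Lie algebroids whose anchor at the base point is invertible for $z\ne0$ comes from exactly one Nijenhuis germ. Theorems \ref{pn} and \ref{pencil} are the corresponding statements for Poisson-Nijenhuis structures.

We then apply this correspondence to stability and linearization. The 1-jet of $N$ defines a linear Lie algebra acting on the cokernel of $N$. If this algebra has maximal dimension and contains the identity, the singular point is stable if and only if the algebra is rigid (Theorem \ref{stab}). The linear part of $N$ at a zero is a left-symmetric algebra. If it has a unit, we classify all germs with this linear part, and show that they are all linearizable if and only if the algebra is rigid (Theorems \ref{moduli} and \ref{lin}). This contains a Nijenhuis counterpart of Conn's theorem \cite{Co}, for algebras whose left multiplications act irreducibly. The criteria for isomorphism and for linearization hold also for smooth tensors with real spectrum. In particular, $\operatorname{diag}(x^1,\dots,x^n)$ is smoothly nondegenerate for every $n$. We make no claim about smooth tensors with non-real eigenvalues, or about linearization for algebras without a unit.

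Several ideas are borrowed. Gelfand and Zakharevich \cite{GZ} reconstructed bi-Hamiltonian manifolds from the leaves of their pencils. The linear model of Theorem \ref{main} is the reduction of holomorphic matrix functions to pencils \cite{GKL}. Pull-backs and splitting of involutive modules are as in \cite{AS}, Lemma \ref{path} follows the standard proof of Mather's versality theorem, and Lemma \ref{euler} is a variant of linearization by Euler-like vector fields \cite{BLM}.

\section{FAMILIES OF LIE ALGEBROIDS AND NIJENHUIS TENSORS}

Let $\K=\R$ or $\mathbb C$. All objects are analytic germs at the origin, except where we speak of the {\em smooth case}, which means $\K=\R$ and $C^\infty$ germs. We write $\cO_x$, $\cO_{x,z}$, and so on, for the rings of germs in the indicated variables, and $A^\top$ for the transposed matrix. The variable $z\in\K$ is a parameter. Thus $\cO^r_{y,z}$ is the Lie algebra of vector fields on $\K^r$ depending on $z$.

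We use the preparation theorem of Weierstrass and Malgrange \cite{Ma} in the following form. If $Q$ is a finitely generated $\cO_{x,z}$-module and the classes of $q_1,\dots,q_n$ span $Q/(x)Q$ over $\K$, then $q_1,\dots,q_n$ generate $Q$ over $\cO_x$.

A $(1,1)$-tensor $N$ is a {\em Nijenhuis tensor} if its torsion
$$
T_N(X,Y)=[NX,NY]-N[X,Y]_N,\qquad [X,Y]_N=[NX,Y]+[X,NY]-N[X,Y],
$$
vanishes. By \cite{BKM}, every Nijenhuis germ is a product of germs which have at the origin either one eigenvalue in $\K$, or one pair of conjugate eigenvalues. A germ of the second kind is holomorphic for a canonical complex structure. Since $T_{N-z}=T_N$, we may and do assume that {\em $N(0)$ is nilpotent}. We say that $N$ has {\em real spectrum} if the eigenvalues of $N(x)$ are real for all small $x$.

\begin{defn}
A {\em family} of rank $r$ and degree $n$ is a submodule $\cF=\rho\,\cO^r_{y,z}$, closed under the Lie bracket, where $\rho(y,z)$ is an $r\times r$ matrix and $\det\rho(0,z)$ has a zero of finite order $n$ at $z=0$. The family is {\em minimal} if $\rho(0,0)=0$. An {\em isomorphism} of families is a diffeomorphism $(y,z)\mapsto(\Phi_z(y),z)$, with $\Phi_z(0)=0$ for all $z$, which carries one module onto the other.
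\end{defn}

The determinant of $\rho$ is not a zero divisor, so the columns $\rho_i$ form a basis of $\cF$. The relations $[\rho_i,\rho_j]=c^k_{ij}\rho_k$ define, for each $z$, a Lie algebroid with anchor $\rho(\cdot,z)$. No condition is imposed on the way these algebroids depend on $z$. By the Smith normal form, the vector space
$$
Q_0=\cO_z^r/\rho(0,z)\cO_z^r
$$
has dimension $n$.

For a $(1,1)$-tensor $N$ on $\K^n$ we put $\cF_N=(N-z)\cO^n_{x,z}$. The identity
\begin{equation}\label{tors}
[(N-z)X,(N-z)Y]=(N-z)[X,Y]_{N-z}+T_N(X,Y)
\end{equation}
shows that, for a Nijenhuis tensor, $\cF_N$ is a family of rank $n$ and degree $n$. Its Lie algebroids are $(TM)_{N-z}$.

Let $F\colon\K^m\times\K\to\K^r$ be a map with $F(0,z)=0$. Put
$$
J=\partial F/\partial x,\qquad \rho_F=\rho(F(x,z),z),\qquad
F^{-1}\cF=\{X\in\cO^m_{x,z}: JX\in\rho_F\cO^r_{x,z}\}.
$$
The module $F^{-1}\cF$ is closed under the bracket. Indeed, if $JX=\rho_Fu$ and $JY=\rho_Fv$, then
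$$
J[X,Y]=\rho_F\bigl(X(v)-Y(u)\bigr)+u^iv^j[\rho_i,\rho_j]\circ F.
$$

\begin{defn}
We call $F$ a {\em transverse map} from a family $\cF'=\rho'\cO^m_{x,z}$ to $\cF$ if $J$ induces an isomorphism of modules $\coker\rho'\to\coker\rho_F$. We call $F$ {\em complete} for $\cF$ if $m=n$ and the columns of $J(0,z)$ form a basis of $Q_0$.
\end{defn}

For a transverse map, $\cF'=F^{-1}\cF$. Cokernels commute with base change. Hence transverse maps can be composed, and they induce isomorphisms of the spaces $Q_0$.

\begin{lem}\label{split}
Every family is isomorphic to a product $\cF^{\min}\times T\K^k$, where $\cF^{\min}$ is minimal and $T\K^k$ stands for the module of all vector fields on $\K^k$. Families joined by a transverse map have isomorphic factors $\cF^{\min}$. The same holds in the smooth case.
\end{lem}

\begin{pf}
Suppose that $\rho_1(0,0)\ne0$. Choose coordinates, depending on $z$, in which $\rho_1=\partial_1$, and subtract functions of $z$ so that they vanish at $y=0$. We may assume that the other columns have no $\partial_1$-component. They form a square matrix $\rho'$ with $\partial_1\rho'=\rho'C$. If $\partial_1\Theta=-C\Theta$ and $\Theta|_{y^1=0}=\id$, then $\rho'\Theta$ does not depend on $y^1$. This splits off one factor $T\K$, and we continue by induction.

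The inclusion of the first factor and the projection onto it are transverse. A transverse map between minimal families has invertible $J(0,0)$, so it is an isomorphism.
\end{pf}

We call $\cF^{\min}$ the {\em minimal model} of $\cF$.

\begin{thm}\label{main}\
\begin{description}
\item[(a)] Nijenhuis germs $N$ and $N'$ are isomorphic if and only if the families $\cF_N$ and $\cF_{N'}$ are isomorphic. This holds also in the smooth case, provided that $N'$ has real spectrum.
\item[(b)] The assignment $N\mapsto\cF_N^{\min}$ is a bijection between isomorphism classes of Nijenhuis germs on $\K^n$, nilpotent at the origin, and isomorphism classes of minimal families of degree $n$. The rank of $\cF_N^{\min}$ is the number of Jordan blocks of $N(0)$.
\end{description}
\end{thm}

We need three more lemmas.

\begin{lem}\label{div}
For any $(1,1)$-tensor $N$ with $N(0)$ nilpotent,
$$
\cO^n_{x,z}=\cO^n_x\oplus\cF_N.
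$$
Consequently, $\cF_{N'}=\cF_N$ implies $N'=N$, and if $\cF_N$ is closed under the bracket, then $N$ is a Nijenhuis tensor. The same holds in the smooth case if $N$ has real spectrum.
\end{lem}

\begin{pf}
At $x=0$ we have $z^kv\equiv N(0)^kv$ modulo $\cF_N$, so constant vectors span the quotient. The preparation theorem gives $\cO^n_{x,z}=\cO^n_x+\cF_N$.

Let $X(x)=(N(x)-z)u(x,z)$, and fix a small $x$. All eigenvalues of $N(x)$ lie in the domain of $u(x,\cdot)$; in the real analytic case we complexify $u$. So the rational function $(N(x)-z)^{-1}X(x)$ has no poles. It vanishes at infinity, hence $X=0$, and the sum is direct. For the last assertions, apply this to the columns of $N'-N=(N'-z)-(N-z)$, and to $T_N(X,Y)$ in (\ref{tors}).
\end{pf}

\begin{lem}\label{exist}
If $F$ is complete for $\cF$, there is a unique Nijenhuis germ $N$ such that $F$ is a transverse map from $\cF_N$ to $\cF$.
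\end{lem}

\begin{pf}
By the preparation theorem, the columns of $J$ generate $\coker\rho_F$ over $\cO_x$. Hence there are matrices $N(x)$ and $a(x,z)$ such that
\begin{equation}\label{defN}
J(N-z)=\rho_F\,a .
\end{equation}
The matrix $N(0)$ represents multiplication by $z$ on $Q_0$, so it is nilpotent.

The map $(J,\rho_F)\colon\cO^{n+r}_{x,z}\to\cO^r_{x,z}$ is onto, so its kernel is free of rank $n$. Projecting the kernel to the first summand, we get $F^{-1}\cF=\sigma\cO^n_{x,z}$ for an $n\times n$ matrix $\sigma$. Since $\coker\sigma\cong\coker\rho_F$, the function $\det\sigma(0,z)$ has a zero of order $n$. By (\ref{defN}), $N-z=\sigma b$, and a comparison of determinants at $x=0$ shows that $b$ is invertible. Thus $\cF_N=F^{-1}\cF$, and Lemma \ref{div} applies.
\end{pf}

\begin{lem}\label{path}
Let $F$ and $F'$ be complete for $\cF$. There are a diffeomorphism $\phi$ of $(\K^n,0)$, independent of $z$, and a path of maps $G_t$, piecewise analytic in $t\in[0,1]$, such that
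\begin{equation}\label{flow}
G_0=F,\qquad G_1(x,z)=F'(\phi(x),z),\qquad \dot G_t=\rho(G_t,z)\,u_t(x,z)
\end{equation}
for some $u_t$. The module $G_t^{-1}\cF$ does not depend on $t$. The same holds in the smooth case, with a piecewise smooth path.
\end{lem}

\begin{pf}
After a linear change of $x$ in $F'$, both maps define the same basis of $Q_0$. Then every $F_t=(1-t)F+tF'$ is complete. Near any $t_0\in[0,1]$, the preparation theorem in the variables $(x,t-t_0)$ gives
$$
\dot F_t+\frac{\partial F_t}{\partial x}X_t\in\rho_{F_t}\cO^r ,
$$
where $X_t$ does not depend on $z$. At $x=0$ we have $\dot F_t=0$, so $X_t(0)=0$ by completeness. Divide $[0,1]$ into finitely many intervals on which such $X_t$ exist, and let $\phi_t$ be the resulting flow. Then $G_t(x,z)=F_t(\phi_t(x),z)$ satisfies (\ref{flow}).

Now write $\rho$ for $\rho(G_t,z)$ and $J$ for $\partial G_t/\partial x$. Put $B=u^i\,\partial\rho_i/\partial y$ and $C^k_j=u^ic^k_{ij}$, both evaluated along $G_t$, and $U=\partial u/\partial x$. From (\ref{flow}) we get
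\begin{equation}\label{ode}
\dot J=BJ+\rho U,\qquad \dot\rho=B\rho+\rho C .
\end{equation}
Let $JX=\rho w$ at some moment, and extend $w$ to all $t$ by the equation $\dot w=UX-Cw$. Then $D=JX-\rho w$ satisfies $\dot D=BD$, so it vanishes for all $t$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{main}]
(a) Necessity is clear. Let $\Phi$ be an isomorphism from $\cF_N$ to $\cF_{N'}$. For both families, the standard constant vectors form a basis of $Q_0$. Hence $F(x,z)=\Phi_z(x)$ and $F'(x,z)=x$ are both complete for $\cF_{N'}$. Lemma \ref{path} gives
$$
\cF_N=G_0^{-1}\cF_{N'}=G_1^{-1}\cF_{N'}=\cF_{\phi^*N'},
$$
and $N=\phi^*N'$ by Lemma \ref{div}.

(b) The rank of the minimal model is $r=\dim\ker N(0)$, and $\cF_N\cong\cF_N^{\min}\times T\K^{n-r}$. So injectivity follows from (a). Given a minimal family $\cF$, choose $q_1,\dots,q_n\in\cO^r_z$ representing a basis of $Q_0$. The map $F=x^iq_i(z)$ is complete. Lemma \ref{exist} provides $N$, and $\cF_N^{\min}\cong\cF$ by Lemma \ref{split}.
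\end{pf}

{\bf Remark.} Lemmas \ref{split}--\ref{path} remain true, with the same proofs, when all data depend on a further parameter $s$ near $0$. Nilpotency, minimality, completeness and the conditions $F(0,z)=0$, $\phi(0)=0$ then refer to $s=0$ only.

\medskip
{\bf Example.} For $r=1$ the bracket condition is empty. Hence the Nijenhuis germs for which $N(0)$ is one nilpotent Jordan block of size $n$ are classified by functions $h(y,z)$ with $h(0,z)$ of order $n$, modulo
$$
h(y,z)\sim \epsilon(y,z)\,h(\Phi_z(y),z),\qquad \epsilon(0,0)\ne0,\quad\Phi_z(0)=0 .
$$
In other words, they are classified by plane curve singularities, equipped with a projection and a section of it. For $F=x^1+x^2z+\dots+x^nz^{n-1}$, the tensor $N$ is the companion matrix of the Weierstrass polynomial of $h(F,z)$. Companion forms of this kind were found in \cite{BKM3}; Theorem \ref{main} decides, in every dimension, which of them are isomorphic.

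\section{POISSON-NIJENHUIS STRUCTURES AND POISSON PENCILS}

Let $(P,N)$ be a Poisson-Nijenhuis structure \cite{KSM,GU}. Then so is $(P,N-z)$, and
$$
P_z=(N-z)P=P(N-z)^\top
$$
is a pencil of Poisson tensors. The map $N^\top$ is a morphism from the cotangent Lie algebroid of $NP$ to that of $P$ (\cite{GU}, Theorems 2.2 and 3.5). Thus $\wedge N$ intertwines the differentials $[P,\cdot\,]$ and $[NP,\cdot\,]$. Applied to $N-z$ and to a vector field $X$, this gives
\begin{equation}\label{key}
\pounds_{(N-z)X}P_z=(N-z)(\pounds_XP)(N-z)^\top .
\end{equation}

\begin{thm}\label{pn}
Germs of Poisson-Nijenhuis structures $(P,N)$ and $(P',N')$ are isomorphic if and only if there is an isomorphism $\Phi$ from $\cF_N$ to $\cF_{N'}$ with $(\Phi_z)_*P_z=P'_z$. This holds also in the smooth case, provided that $N'$ has real spectrum.
\end{thm}

\begin{pf}
Only sufficiency needs a proof. Take the path $G_t$ from $\Phi$ to $\phi$ which was used for Theorem \ref{main}(a), and keep the notation of (\ref{ode}), with $\rho=N'(G_t)-z$. The proof of Lemma \ref{path} gives matrices $a_t$ with $J(N-z)=\rho a$. By (\ref{ode}) and (\ref{key}),
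\begin{align*}
\tfrac{d}{dt}(JP_zJ^\top)&=B\,JP_zJ^\top+JP_zJ^\top B^\top+\rho\,(UPa^\top+aPU^\top)\,\rho^\top,\\
\tfrac{d}{dt}P'_z(G_t)&=B\,P'_z(G_t)+P'_z(G_t)B^\top+\rho\,(u^i\partial_iP')\,\rho^\top .
\end{align*}
So $\Delta=JP_zJ^\top-P'_z(G_t)$ satisfies an equation
$$
\dot\Delta=B\Delta+\Delta B^\top+\rho S\rho^\top,\qquad\Delta_0=0 .
$$
Let $\dot w=S-Cw-wC^\top$ and $w_0=0$. Then $\rho w\rho^\top$ solves the same initial value problem, hence $\Delta=\rho w\rho^\top$.

Put $t=1$ and identify the two manifolds by $\phi$, so that $N=N'$. We obtain $(P-P')(N-z)^\top=(N-z)w(N-z)^\top$, that is, $P-P'=(N-z)w$. By Lemma \ref{div}, $P=P'$.
\end{pf}

{\bf Remark.} An isomorphism of Lie bialgebroids preserves the images of the anchors and the Poisson tensor induced on the base. Hence the family of Lie bialgebroids $((TM)_{N-z},(T^*M)_P)$, taken up to isomorphisms which depend on $z$ and fix the base point, is a complete invariant of $(P,N)$. No assumption on the rank of $P$ is needed.

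\medskip
For invertible $P$ we can also say which invariants occur.

\begin{defn}
A {\em Poisson family} of degree $n$ is a curve $\Pi_z$ of Poisson tensors on $(\K^r,0)$ such that $\det\Pi_z(0)$ has a zero of order $n$ at $z=0$. It is {\em minimal} if $\Pi_0(0)=0$. Isomorphisms are curves of Poisson diffeomorphisms which fix the origin.
\end{defn}

Apply the splitting theorem \cite{We} on $\K^r\times\K$, where $z$ is a Casimir function, and subtract functions of $z$ from the new coordinates. This shows that a Poisson family is isomorphic to the product of a minimal one, $\Pi^{\min}$, and a constant symplectic structure.

\begin{thm}\label{pencil}
The assignment $(P,N)\mapsto (P_z)^{\min}$ is a bijection between isomorphism classes of Poisson-Nijenhuis germs on $\K^n$, with $P$ invertible and $N(0)$ nilpotent, and isomorphism classes of minimal Poisson families of degree $n$.
\end{thm}

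\begin{pf}
A Poisson family defines the family $\Pi\cO^r_{y,z}$ and the closed meromorphic 2-forms $\Pi_z^{-1}$. Call a transverse map $F$ from $\Pi'$ to $\Pi$ {\em admissible} if $F^*\Pi_z^{-1}-\Pi_z'^{-1}$ has no poles. Compositions of admissible maps are admissible, and so are the inclusion of $\Pi^{\min}$ and the projection onto it.

Minimal Poisson families joined by an admissible map are isomorphic. Indeed, the map is a diffeomorphism, so we may assume that $\Pi'^{-1}=\Pi^{-1}+d\beta$ with $\beta(0,z)=0$. The inverses $\Pi^t=(1+t\,\Pi\,d\beta)^{-1}\Pi$ of the forms $\Pi^{-1}+t\,d\beta$ have no poles, because $\Pi_0(0)=0$. The Moser vector field, obtained by contracting $\Pi^t$ with $\beta$, is therefore analytic, and it vanishes at $y=0$. Its flow is the required isomorphism. In particular, $\Pi^{\min}$ is unique up to isomorphism.

If $(P_z)^{\min}\cong(P'_z)^{\min}$, then the Poisson families $P_z$ and $P'_z$ are isomorphic. Since $\cF_N=P_z\cO^n_{x,z}$, injectivity follows from Theorem \ref{pn}.

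Now let $\Pi$ be a minimal Poisson family. Choose a complete map $F$ for $\rho=\Pi$, and let $N$ be given by Lemma \ref{exist}. The closed form $\Omega_z=J^\top\rho_F^{-1}J$ satisfies $\Omega_z(N-z)=J^\top a$ by (\ref{defN}). Applying Lemma \ref{div} to $N^\top$, we write $J^\top a=\omega+b(N-z)$, with $\omega$ independent of $z$. Then
\begin{equation}\label{res}
\Omega_z=\omega(N-z)^{-1}+b,\qquad
\omega N^k=-\frac1{2\pi i}\oint z^k\Omega_z\,dz ,
\end{equation}
where the integral is taken over a small circle. So all the $\omega N^k$ are closed 2-forms, and $\omega N=N^\top\omega$.

To see that $\omega$ is nondegenerate, put $x=0$ and let $\omega v=0$. Then $\omega N^kv=0$ for all $k$. For $\alpha=\rho_F^{-1}Jv$, it follows that $J^\top\alpha=bv$ and $\rho_F^\top\alpha=-Jv$ have no pole at $z=0$. The columns of $J$ and $\rho_F$ span $\K^r$, so $\alpha$ has no pole. Thus $Jv$ vanishes in $Q_0$, and $v=0$.

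Since $N$ is a Nijenhuis tensor and $\omega$, $\omega N$ are closed, $P=\omega^{-1}$ and $N$ form a Poisson-Nijenhuis structure \cite{KSM}. The first formula in (\ref{res}) says that $F$ is an admissible map from $P_z$ to $\Pi$. Hence $(P_z)^{\min}\cong\Pi$.
\end{pf}

{\bf Example.} Let $\Pi$ be any analytic Poisson germ which vanishes at the origin and is generically symplectic. Let $\gamma$ be a curve through the origin which is not contained in the degeneracy locus. Applying Theorem \ref{pencil} to $\Pi(y+\gamma(z))$, we find that $\Pi$ is the transverse structure of a member of a nondegenerate Poisson pencil. For linear $\Pi$ and $\gamma$, this is the usual shift of the argument.

\section{STABLE SINGULAR POINTS}

Let $V=\coker N(0)$ and $r=\dim V$. The isotropy algebra $\ker N(0)$ of $(TM)_N$ acts on $V$. Its image $\fg\subset\gl(V)$ consists of the operators induced by
$$
v\mapsto(\partial_vN)(0)\,\xi,\qquad \xi\in\ker N(0).
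$$
We call $\fg$ the {\em normal algebra} of $N$ at the origin, and define it in the same way at other points. It is formed by the operators which the fields of $\cF_N$ vanishing at $(0,0)$ induce on $V$. So it is also the span of the linear parts, at $z=0$, of the generators of $\cF_N^{\min}$.

\begin{defn}
The germ $N$ is of {\em Euler type} if $\dim\fg=r$ and $\id\in\fg$. It is {\em stable} if, for every deformation $N_s$ of $N=N_0$ through Nijenhuis tensors, there is a deformation $\phi_s$ of the identity map with $\phi_s^*N_s=N$. The maps $\phi_s$ may move the origin.
\end{defn}

A subalgebra of $\gl(V)$ is {\em rigid} if all nearby subalgebras of the same dimension are conjugate to it. We use two standard facts about algebraic group actions. First, an orbit is a locally closed submanifold, so an analytic or smooth map into it lifts locally to the group. Second, if an orbit is not open in an invariant algebraic set, then every point of the orbit is the origin of an analytic curve in this set which lies outside the orbit for small positive values of the parameter (the curve selection lemma).

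We write $\cL(\fg_z)$ for the module generated by the linear vector fields $y\mapsto Ay$, $A\in\fg_z$.

\begin{thm}\label{stab}
Let $N$ be of Euler type.
\begin{description}
\item[(a)] There are a curve of subalgebras $\fg_z$ with $\fg_0=\fg$, and a curve $\gamma$ in $V$ with $\gamma(0)=0$, such that $\cF_N^{\min}$ is $\cL(\fg_z)$ with the origin moved to $\gamma(z)$.
\item[(b)] The germ $N$ is stable if and only if $\fg$ is rigid. Rigidity implies stability also in the smooth case, provided that $N$ has real spectrum.
\item[(c)] If $\fg$ is rigid, it contains its centralizer in $\gl(V)$. The converse holds if $\fg$ acts completely reducibly.
\end{description}
\end{thm}

We first linearize the family. In the next lemma, $p$ is any finite set of parameters.

\begin{lem}\label{euler}
Let the columns of an $r\times r$ matrix $\rho(y,p)$ generate a module closed under the bracket. Suppose that $\rho(0,0)=0$, and that the linear parts of the columns at $p=0$ are independent and have $\id$ in their span. Then $\rho(\cdot,p)$ has exactly one zero $c(p)$ near the origin, and the linear parts of the columns at $c(p)$ span a Lie algebra $\fg_p$. There are coordinates of the form $y-c(p)+O(|y-c(p)|^2)$ in which the module is $\cL(\fg_p)$. The same holds in the smooth case.
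\end{lem}

\begin{pf}
Let $Z$ be the constant combination of the columns whose linear part at $p=0$ is $\id$. Write $[Z,\rho]=\rho C$. A comparison of linear parts gives $C(0,0)=0$. The field $Z$ has a unique zero $c(p)$, which we move to the origin. Then $Z=B(p)y+q(y,p)$, with $B(0)=\id$ and $q=O(|y|^2)$. Put $C_0=C(0,p)$. At $y=0$ we have $-B\rho(0,p)=\rho(0,p)C_0$. The spectra of $-B$ and $C_0$ are disjoint, so $\rho(0,p)=0$. Taking linear parts of the brackets, we see that $\fg_p$ is a Lie algebra.

We work on a ball, complex in the analytic case, on which $\|\partial Z/\partial y-\id\|\le\frac1{10}$ and $\|C\|\le\frac1{10}$. We write $f_\tau\prec e^{k\tau}$ if $f_\tau$ and each of its derivatives in $(y,p)$ are bounded, for $\tau\ge0$, by $e^{k\tau}$ times a polynomial in $\tau$.

The flow $\lambda_\tau$ of $-Z$ satisfies $\lambda_\tau\prec e^{-9\tau/10}$. For $\lambda_\tau$ itself this is immediate. A derivative $w$ of $\lambda_\tau$ satisfies $\dot w=-(\partial Z/\partial y)w+R$, where every term of $R$ either contains a derivative of $\lambda_\tau$ of lower order or is $O(|\lambda_\tau|)$. So the estimate follows by induction. Consequently,
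$$
\tfrac{d}{d\tau}\bigl(e^{\tau B}\lambda_\tau\bigr)=-e^{\tau B}q(\lambda_\tau,p)\prec e^{-7\tau/10}.
$$
The limit $H=\lim e^{\tau B}\lambda_\tau$ therefore exists with all derivatives. It satisfies $H=y+O(|y|^2)$ and $H\circ\lambda_\tau=e^{-\tau B}H$. Taking $H$ as the new coordinates, we may assume that $Z=By$.

Now put
$$
\rho^\tau(y)=e^{\tau B}\rho(e^{-\tau B}y)\,e^{\tau C_0}.
$$
The relation $[Z,\rho]=\rho C$ gives $\dot\rho^\tau=\rho^\tau D_\tau$, where
$$
D_\tau=e^{-\tau C_0}\bigl(C_0-C(e^{-\tau B}y,p)\bigr)e^{\tau C_0}\prec e^{-7\tau/10}.
$$
Hence $\rho^\tau=\rho\,\Theta_\tau$, where $\dot\Theta_\tau=\Theta_\tau D_\tau$ and $\Theta_0=\id$. The matrices $\Theta_\tau$ converge with all derivatives to a matrix $\Theta$, and they equal $\id$ at $y=0$. In particular, $\rho^\tau$ has the same linear part as $\rho$. By its definition, the remaining part of $\rho^\tau$ is $O(e^{(11-18+1)\tau/10})$, which tends to zero. Thus $\rho\,\Theta$ is the linear part of $\rho$.
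\end{pf}

\begin{pf}[Proof of Theorem \ref{stab}]
Let $N_s$ be a deformation of $N$. Lemma \ref{split} with a parameter, followed by Lemma \ref{euler} with $p=(z,s)$, gives coordinates in which
$$
\cF_{N_s}=\cL(\fg_{z,s})\times T\K^{n-r}.
$$
Let $F_s(x,z)\in V$ be the projection onto the first factor, and take $\gamma(z)=F_0(0,z)$ as the origin of $V$. For $s=0$ this proves (a). The map $F_0$ is transverse, hence complete.

(b) Let $\fg$ be rigid. After a linear change of coordinates depending on $(z,s)$, we have $\fg_{z,s}=\fg$. Then $\cF_{N_s}=F_s^{-1}\cL(\fg)$ and $\cF_N=F_0^{-1}\cL(\fg)$. Apply Lemma \ref{path}, with the parameter $s$, to $F_0$ and $F_s$. We get $\phi_s$ with $\cF_{\phi_s^*N_s}=\cF_N$, so $\phi_s^*N_s=N$ by Lemma \ref{div}. Finally, replace $\phi_s$ by $\phi_s\phi_0^{-1}$.

Conversely, let $N$ be stable. Suppose that a deformation satisfies $\cF_{N_s}=F_s^{-1}\cL(\fg_{z,s})$, where the $F_s$ are submersions in $x$ and $\fg_{0,0}=\fg$. At the point $x=\phi_s(0)$, the kernel of $N_s$ has dimension $r$. Since $\fg_{0,s}$ contains an invertible operator, this forces $F_s(x,0)=0$. The normal algebra at $x$ is then $\fg_{0,s}$, which is therefore conjugate to $\fg$.

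We use this twice. For $N_s=N-s$ we can take $\fg_{z,s}=\fg_{z+s}$. So all $\fg_z$ are conjugate to $\fg$, and we may assume that $\fg_z=\fg$. Next, let $\fh_s$ be any analytic curve of subalgebras with $\fh_0=\fg$. Lemma \ref{exist} with a parameter gives a deformation of $N$ with $\cF_{N_s}=F_0^{-1}\cL(\fh_s)$. Hence $\fh_s$ is conjugate to $\fg$ for small $s$, and $\fg$ is rigid by curve selection.

(c) If $B\notin\fg$ commutes with $\fg$, then
\begin{equation}\label{def}
\fh_s=\{A+s\tr(A)B: A\in\fg\}
\end{equation}
is a curve of subalgebras which do not contain $\id$ for $s\ne0$. So $\fg$ is not rigid.

If $\fg$ acts completely reducibly, it is reductive, and $\gl(V)$ is a completely reducible $\fg$-module. If moreover $\fg$ contains its centralizer, then $\gl(V)/\fg$ has no nonzero invariants. The cohomology of a reductive algebra with coefficients in a completely reducible module without invariants vanishes \cite{HS}. By Richardson's theorem \cite{Ri}, $H^1(\fg,\gl(V)/\fg)=0$ implies that $\fg$ is rigid.
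\end{pf}

{\bf Example.} Let $\fg\ni\id$ be rigid, with $\dim\fg=\dim V$. Let $\gamma$ be any curve with $\gamma(0)=0$ and $\fg\,\gamma(z)=V$ for $z\ne0$. By Theorems \ref{main} and \ref{stab}, the pair $(\fg,\gamma)$ defines a stable Nijenhuis germ, and all stable germs of Euler type arise in this way. For $\fg=\gl_1$ and $\gamma=z^n$ we recover the stable points of \cite{BKM}.

To get others, take a Dynkin quiver and a positive root $d$ with full support. The algebra $\fg=(\bigoplus\gl_{d_i})/\K$ has an open orbit in the space $V$ of representations, and $\dim\fg=\dim V$ (see \cite{BM}). Its centre rescales independently the summands of $V$ attached to the arrows, and these summands are absolutely irreducible. So $\fg$ contains $\id$ and its own centralizer, and it is rigid by (c). Rigidity of the corresponding linear free divisors was proved in \cite{To}.

\section{LINEARIZATION OF NIJENHUIS TENSORS}

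An algebra $\fa$, with left and right multiplications $L_\xi$ and $R_\xi$, is {\em left-symmetric} if $[L_\xi,L_\eta]=L_{\xi\eta-\eta\xi}$. This says exactly that the linear tensor $x\mapsto R_x$ is a Nijenhuis tensor. At a point $c$ where a Nijenhuis tensor is scalar, the product $\xi\eta=(\partial_\eta N)(c)\,\xi$ makes the tangent space a left-symmetric algebra \cite{Ko}.

\begin{defn}
The algebra $\fa$ is {\em nondegenerate} if every Nijenhuis germ $N=R_x+O(|x|^2)$ is isomorphic to $R_x$. It is {\em rigid} if all nearby left-symmetric products on the same space give isomorphic algebras.
\end{defn}

We shall use two elementary observations.
\begin{enumerate}
\item[(i)] Left-symmetric products on $V$ with a right unit $e$ correspond to subalgebras $\fg\subset\gl(V)$ for which $A\mapsto Ae$ is a bijection $\fg\to V$. Here $\fg=L(\fa)$, and $L_\xi$ is the element of $\fg$ which sends $e$ to $\xi$.
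\item[(ii)] Let $\fg_z$ be a curve of such subalgebras, and let $v$, $v'$ be curves with $v(0)=v'(0)=e$. By the implicit function theorem, $v'(z)=e^{A(z)}v(z)$ for a curve $A(z)\in\fg_z$. The operator $e^{A(z)}$ normalizes $\fg_z$.
\end{enumerate}

\begin{thm}\label{moduli}
Let $\fa$ have a two-sided unit $e$, and let $N$, $N'$ be Nijenhuis germs of the form $R_x+O(|x|^2)$.
\begin{description}
\item[(a)] There is a unique curve $c$ through the origin with $N(c(z))=z\id$. We denote by $\fa_z(N)$ the left-symmetric algebra at $c(z)$.
\item[(b)] The germs $N$ and $N'$ are isomorphic if and only if there is a curve of isomorphisms $\fa_z(N)\to\fa_z(N')$.
\item[(c)] Every analytic curve of left-symmetric products
$$
\xi\circ_z x=\sum_{k\ge0}z^kR^{(k)}_x\xi,\qquad R^{(0)}=R,
$$
is isomorphic to $\fa_z(N)$ for some $N$. One can take the germ defined by
\begin{equation}\label{nf}
N=\sum_{k\ge0}N^kR^{(k)}_x,\qquad N(0)=0 .
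\end{equation}
\end{description}
In the smooth case (a) holds, and (b) holds if $N'$ has real spectrum.
\end{thm}

\begin{pf}
(a) The map $L$ is injective and $L_e=\id$, so Lemma \ref{euler} applies to $\rho=N-z$. It gives the curve $c$. Differentiating $N(c(z))=z\id$, we see that $\dot c(z)$ is a right unit of $\fa_z(N)$. In particular, $\dot c(0)=e$.

(b) Necessity is clear. Lemma \ref{euler} identifies $\cF_N$ with $\cL(\fg_z)$, where $\fg_z=L(\fa_z(N))$. The point $x=0$ has the new coordinates $-c(z)+O(z^2)=-zv(z)$, with $v(0)=e$. For $N'$ we have similar data $\fg'_z$ and $v'$. A curve of isomorphisms $g(z)$ conjugates $\fg_z$ to $\fg'_z$, and $g(0)e=e$. By (ii), we can modify $g$ so that it still conjugates these algebras and $g(z)v(z)=v'(z)$. It then defines an isomorphism from $\cF_N$ to $\cF_{N'}$, and Theorem \ref{main}(a) applies.

(c) By (\ref{tors}), the fields $x\mapsto\xi\circ_zx-z\xi$ span a Lie algebra for each $z$. They form a family $\cF$ with $\rho(0,z)=-z\id$, for which $F(x,z)=x$ is complete. Lemma \ref{exist} gives a Nijenhuis germ with $\cF_N=\cF$ and $N(0)=0$. A series $\sum z^kX_k(x)$ is congruent to $\sum N^kX_k$ modulo $\cF_N$. Applying this to the generators of $\cF$, we obtain (\ref{nf}) from Lemma \ref{div}. In particular, $N=R_x+O(|x|^2)$.

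The generators of $\cF$ vanish at $c(z)$. Hence $c(z)/z$ is a right unit for $\circ_z$, and the products of $\circ_z$ and $\fa_z(N)$ have the same Lie algebra of left multiplications. Their right units $c(z)/z$ and $\dot c(z)$ both equal $e$ at $z=0$. By (i) and (ii), the two curves of algebras are isomorphic.
\end{pf}

\begin{thm}\label{lin}
For a left-symmetric algebra $\fa$ with a unit, the following are equivalent:
\begin{description}
\item[(a)] $\fa$ is nondegenerate;
\item[(b)] $\fa$ is rigid;
\item[(c)] the subalgebra $L(\fa)\subset\gl(\fa)$ is rigid;
\item[(d)] the germ $R_x$ is stable.
\end{description}
If $\K=\R$ and $R_x$ has real spectrum, they are also equivalent to nondegeneracy in the smooth case.
\end{thm}

\begin{pf}
For the linear tensor, $c(z)=ze$ and $\fa_z(R)=\fa$. If $\fa$ is not rigid, curve selection and Theorem \ref{moduli}(c) give an analytic $N$ with $\fa_z(N)\not\cong\fa$ for small $z>0$. This germ cannot be linearized, even by a smooth diffeomorphism. So (a) implies (b).

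By (i), a subalgebra close to $L(\fa)$ comes from a product close to that of $\fa$. So (b) implies (c).

Assume (c), and let $N=R_x+O(|x|^2)$. There is a curve $g(z)$, with $g(0)=\id$, which conjugates $L(\fa_z(N))$ to $L(\fa)$. By (ii) we may assume that $g(z)\dot c(z)=e$. By (i), $g(z)$ is then an isomorphism $\fa_z(N)\to\fa$. Theorem \ref{moduli}(b) with $N'=R$ gives (a), also in the smooth case when $R_x$ has real spectrum.

Finally, $R_x$ is of Euler type with normal algebra $L(\fa)$. So (c) and (d) are equivalent by Theorem \ref{stab}.
\end{pf}

\begin{thm}\label{conn}\
\begin{description}
\item[(a)] A complex left-symmetric algebra with nonzero product, whose left multiplications act irreducibly, is nondegenerate.
\item[(b)] A semisimple associative algebra is nondegenerate if and only if it is commutative.
\item[(c)] Every smooth Nijenhuis germ of the form $\operatorname{diag}(x^1,\dots,x^n)+O(|x|^2)$ is smoothly linearizable.
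\end{description}
\end{thm}

\begin{pf}
(a) If $L_\xi=0$, then $L_{\eta\xi}=[L_\eta,L_\xi]=0$. So $\ker L$ is an invariant subspace, and it is zero. The algebra $\fg=L(\fa)$ is reductive, and its centralizer consists of scalars. The cocycle $L_\xi\mapsto\xi$ is a coboundary \cite{HS}, which means that there is a right unit $e$. If $\fg$ were semisimple, we would have $\tr R_e=\tr L_e-\tr\operatorname{ad}_e=0$, whereas $R_e=\id$. Hence $L_u=\id$ for some $u$, and $u=ue=e$. Now apply Theorems \ref{stab}(c) and \ref{lin}.

(b) The left multiplications act completely reducibly. Their centralizer consists of the operators $R_b$, and $R_b\in L(\fa)$ exactly when $b$ is central. The same two theorems apply.

(c) This is the algebra $\R^n$ from (b), and its spectrum is real.
\end{pf}

{\bf Example.} By (i), part (a) covers the actions of $\gl_2$ on $S^3\mathbb C^2$, of $\mathfrak{sl}_3\oplus\gl_2$ on $S^2\mathbb C^3\otimes\mathbb C^2$, and of $\mathfrak{sl}_5\oplus\gl_4$ on $\wedge^2\mathbb C^5\otimes\mathbb C^4$, which have open orbits \cite{SK}.

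For a full matrix algebra and a traceless matrix $b\ne0$, the curve (\ref{def}) leads to the products $\xi\circ_zx=\xi x+z\tr(\xi)[x,b]$, known from \cite{Ba}. Equation (\ref{nf}) then gives the non-linearizable Nijenhuis tensor
$$
N(x)\xi=\xi x+\tr(\xi)\,[x,b]\,x .
$$

One might expect an algebra to be nondegenerate whenever the eigenvalues of $R_x$ are functionally independent, as they are in the diagonal case. This fails in dimension six.

\medskip
{\bf Example.} On $\K^6$, with coordinates $x,y,t,u,v,w$, let $\fg_\lambda$ be spanned by the Euler field and
\begin{gather*}
X_1=y\partial_x+t\partial_y-v\partial_u-2(1-\lambda)w\partial_v,\qquad
X_2=2x\partial_x+y\partial_y-v\partial_v-2w\partial_w,\\
X_3=u\partial_u+v\partial_v+w\partial_w,\qquad
X_4=y\partial_u-t\partial_v,\qquad
X_5=2\lambda x\partial_u-y\partial_v+t\partial_w .
\end{gather*}
Each $X_i$ is an eigenvector of $\operatorname{ad}X_2$ and $\operatorname{ad}X_3$. Moreover, $[X_1,X_4]=[X_4,X_5]=0$ and $[X_1,X_5]=(2\lambda-1)X_4$. So $\fg_\lambda$ is a Lie algebra. Up to sign, the determinant of the six fields is $f_\lambda=t\,q\,g_\lambda$, with the irreducible factors
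$$
q=y^2-2xt,\qquad g_\lambda=ut^2+vyt+w(y^2-2\lambda xt).
$$
It does not vanish at $e=(1,0,1,1,0,0)$, so (i) gives a left-symmetric algebra with unit $e$. The eigenvalues of $R_\xi$ are the roots $z$ of $f_\lambda(\xi-ze)$. They are generically simple, because $f_\lambda$ has no multiple factors, and each has derivative $1$ along $e$. The differentials of distinct eigenvalues of a Nijenhuis tensor belong to distinct eigenspaces of its transpose \cite{BKM}. Hence the six eigenvalues are functionally independent.

Suppose that a linear map $T$ conjugates $\fg_\lambda$ to $\fg_\mu$. Then it preserves $t$ and $q$, and takes $g_\mu$ to $g_\lambda$, up to constant factors. Let $q\circ T=\kappa q$. Reducing modulo $t$, we see that $y\circ T$ is a combination of $y$ and $t$. So $T$ preserves $W=\langle t^2,yt\rangle$, and multiplies both $y^2$ and $xt$ by $\kappa$ modulo $W$. The derivatives of $g_\lambda$ along the kernel of $q$ span $W+\K(y^2-2\lambda xt)$, and therefore $\lambda=\mu$. Thus no $\fg_\lambda$ is rigid, and all these algebras are degenerate by Theorem \ref{lin}.

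\begin{thebibliography}{99}

\bibitem{AS} I. Androulidakis and G. Skandalis, The holonomy groupoid of a singular foliation, {\em J. Reine Angew. Math.} {\bf 626} (2009), 1--37.

\bibitem{Ba} O. Baues, Left-symmetric algebras for $\gl(n)$, {\em Trans. Amer. Math. Soc.} {\bf 351} (1999), 2979--2996.

\bibitem{BKM} A. V. Bolsinov, A. Yu. Konyaev and V. S. Matveev, Nijenhuis geometry, {\em Adv. Math.} {\bf 394} (2022), 108001.

\bibitem{BKM3} A. V. Bolsinov, A. Yu. Konyaev and V. S. Matveev, Nijenhuis geometry III: gl-regular Nijenhuis operators, {\em Rev. Mat. Iberoam.} {\bf 40} (2024), 155--188.

\bibitem{BM} R.-O. Buchweitz and D. Mond, Linear free divisors and quiver representations, in {\em Singularities and Computer Algebra}, Cambridge Univ. Press, 2006, 41--77.

\bibitem{BLM} H. Bursztyn, H. Lima and E. Meinrenken, Splitting theorems for Poisson and related structures, {\em J. Reine Angew. Math.} {\bf 754} (2019), 281--312.

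\bibitem{Co} J. F. Conn, Normal forms for analytic Poisson structures, {\em Ann. of Math.} {\bf 119} (1984), 577--601.

\bibitem{GZ} I. M. Gelfand and I. Zakharevich, On the local geometry of a bihamiltonian structure, in {\em The Gelfand Mathematical Seminars, 1990--1992}, Birkh\"auser, 1993, 51--112.

\bibitem{GKL} I. C. Gohberg, M. A. Kaashoek and D. C. Lay, Equivalence, linearization, and decomposition of holomorphic operator functions, {\em J. Funct. Anal.} {\bf 28} (1978), 102--144.

\bibitem{GU} J. Grabowski and P. Urba\'nski, Lie algebroids and Poisson-Nijenhuis structures, {\em Rep. Math. Phys.} {\bf 40} (1997), 195--208.

\bibitem{HS} G. Hochschild and J.-P. Serre, Cohomology of Lie algebras, {\em Ann. of Math.} {\bf 57} (1953), 591--603.

\bibitem{Ko} A. Yu. Konyaev, Nijenhuis geometry II: Left-symmetric algebras and linearization problem for Nijenhuis operators, {\em Differential Geom. Appl.} {\bf 74} (2021), 101706.

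\bibitem{KS} Y. Kosmann-Schwarzbach, The Lie bialgebroid of a Poisson-Nijenhuis manifold, {\em Lett. Math. Phys.} {\bf 38} (1996), 421--428.

\bibitem{KSM} Y. Kosmann-Schwarzbach and F. Magri, Poisson-Nijenhuis structures, {\em Ann. Inst. H. Poincar\'e Phys. Th\'eor.} {\bf 53} (1990), 35--81.

\bibitem{Ma} B. Malgrange, {\em Ideals of Differentiable Functions}, Oxford Univ. Press, 1966.

\bibitem{MS} M. Manenti and S. Scapucci, On real-analytic non-degeneracy of left-symmetric algebras in dimension 3, arXiv:2611.16954.

\bibitem{Ri} R. W. Richardson, A rigidity theorem for subalgebras of Lie and associative algebras, {\em Illinois J. Math.} {\bf 11} (1967), 92--110.

\bibitem{SK} M. Sato and T. Kimura, A classification of irreducible prehomogeneous vector spaces and their relative invariants, {\em Nagoya Math. J.} {\bf 65} (1977), 1--155.

\bibitem{To} M. Torielli, Deformations of free and linear free divisors, {\em Ann. Inst. Fourier} {\bf 63} (2013), 2097--2136.

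\bibitem{Tu} F.-J. Turiel, Classification locale simultan\'ee de deux formes symplectiques compatibles, {\em Manuscripta Math.} {\bf 82} (1994), 349--362.

\bibitem{We} A. Weinstein, The local structure of Poisson manifolds, {\em J. Differential Geom.} {\bf 18} (1983), 523--557.

\end{thebibliography}
\end{document}
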